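# The classification of algebraic semisimple Frobenius manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the semisimple Frobenius manifolds whose prepotential is an algebraic function, in every dimension and with no assumption on the degrees. They all live on "genus zero" Hurwitz spaces of covers whose Galois group is a finite Coxeter group. This settles Dubrovin's conjecture that such manifolds correspond to quasi-Coxeter conjugacy classes. The correspondence is a bijection, up to Legendre transformations, when the degrees lie in $(0,1]$, and we determine all further solutions outside this range. We also prove that the degree of the Lyashko–Looijenga map counts reduced reflection factorizations, as conjectured by Douvropoulos, Lewis and Morales.

## 1. Introduction

Rejeb [R] computes prepotentials of Hurwitz–Frobenius manifolds in order to obtain explicit solutions of the WDVV equations. We prove a converse: once the symmetric group is replaced by an arbitrary finite Coxeter group, the Hurwitz construction produces *every* algebraic semisimple solution.

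Frobenius manifolds here are complex, of dimension $n$, with flat unit $e$, Euler field $E$ and charge $d$. We identify germs that are analytic continuations of one another. The *degrees* are the eigenvalues of $\nabla E$, so the unit has degree 1. A Frobenius manifold is *algebraic* if its prepotential $F$ is an algebraic function of the flat coordinates $t$. An element of a finite Coxeter group $W$ of rank $n$ is *quasi-Coxeter* if it is a product of $n$ reflections that generate $W$.

**Dubrovin's conjecture** (as stated in [Di], [Se]). *Irreducible semisimple algebraic Frobenius manifolds with positive degrees correspond to quasi-Coxeter conjugacy classes in finite Coxeter groups.*

### Previous results

- Polynomial prepotentials with positive degrees correspond to Coxeter elements. Saito and Dubrovin [D1] constructed them, and Hertling [He] proved that there are no others.
- Finite braid orbits of Stokes matrices and of reflection tuples were related to finite Coxeter groups by Dubrovin–Mazzocco [DM] for $n=3$, and by Stefanov [St] and Michel [Mi] in general.
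- Algebraic manifolds were constructed for the classes of $H_3$ [DM], for the regular classes of Weyl groups (Dinar [Di], after Pavlyk), and for several classes of $H_4$ (Sekiguchi [Se]).
- Feigin, Valeri and Wright [FVW] observed that some two-dimensional examples of negative charge do not seem to fit the conjecture. They suggested adding the hypothesis $d\ge0$.
- Douvropoulos, Lewis and Morales [DLM] conjectured that the Lyashko–Looijenga map of the manifold attached to a quasi-Coxeter element $w$ has degree $|\mathrm{Red}(w)|$. Here $\mathrm{Red}(w)$ is the set of factorizations of $w$ into $n$ reflections.

I know of no earlier construction covering all classes, including the non-regular ones, and of no earlier classification in arbitrary dimension beyond the polynomial case.

### Results

Let $\mathbf s=(s_1,\dots,s_n)$ be reflections generating a finite real reflection group $W$. Let $\mathfrak h$ be its complexified reflection representation, with $\mathfrak h^W=0$ and invariant bilinear form $\langle\,,\rangle$. Put
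$$w=s_1\cdots s_n,\qquad r=\dim\mathfrak h,\qquad f=\dim\mathfrak h^w .$$
We call $\mathbf s$ a **genus zero datum** if $n=r+f$. For a symmetric group this is the Riemann–Hurwitz formula for a rational function. The data with $f=0$ are the reduced factorizations of quasi-Coxeter elements. Braids act on data by the Hurwitz moves $(s_i,s_{i+1})\mapsto(s_is_{i+1}s_i,s_i)$.

For $p\in\mathbb Q$ let $\mathfrak h_p=\ker(w-e^{2\pi ip})$, which is dual to $\mathfrak h_{-p}$. A **boundary condition** is a family of subspaces $L_p\subset\mathfrak h_p$ such that
$$L_0=\mathfrak h_0,\qquad L_p=0\ \ (p\gg0),\qquad L_{-p}=L_p^\perp\ \text{ and }\ L_p\subset L_{p-1}\ \ (p\ne0).$$
The *standard* condition is $L_p=\mathfrak h_p$ for $p\le0$ and $L_p=0$ for $p>0$.

Let $\mathcal K$ be the space of convergent series $\sum x_p\lambda^p$ at $\lambda=\infty$, with $x_p\in\mathfrak h_p$ and $p$ bounded above. Let $\mathcal L\subset\mathcal K$ be the subspace defined by $x_p\in L_p$. The quotient $\mathcal Q=\mathcal L/\partial_\lambda\mathcal L$ is graded, with
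$$\mathcal Q_p=L_p/L_{p+1}\ \ (p\neq-1),\qquad \mathcal Q_{-1}=L_{-1}.$$
Its dimension is $r+f=n$.

Call a semisimple Frobenius manifold **almost algebraic** if the differentials of its flat coordinates are algebraic 1-forms in the canonical coordinates. This class contains the algebraic manifolds, the genus zero Hurwitz–Frobenius manifolds, and the manifolds of extended affine Weyl groups [DZ].

**Theorem A (classification).**

1. *A genus zero datum $\mathbf s$, a boundary condition $\mathcal L$ and an admissible vector $v\in\mathcal Q_p$ define a semisimple Frobenius manifold $M(\mathbf s,\mathcal L,v)$ of charge $-1-2p$. Admissibility is the nondegeneracy condition defined in §3. It holds for every $v\ne0$ when $W$ is irreducible.*
2. *These are exactly the almost algebraic semisimple Frobenius manifolds. The triple $(\mathbf s,\mathcal L,v)$ is unique up to Hurwitz moves and isometries.*
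3. *$M(\mathbf s,\mathcal L,v)$ is algebraic if and only if $L_{-1}=0$ and $d\neq3$.*

Now let $W$ be irreducible and $w$ quasi-Coxeter, with eigenvalues $e^{2\pi i\nu_a}$, where $0<\nu_1\le\dots\le\nu_n<1$. Let $0\ne v\in\mathfrak h_\nu$ with $0<\nu<1$. Write $M(W,w,v)$ for the manifold given by a reduced factorization of $w$, the standard condition, and the class of $v\lambda^{\nu-1}$.

**Theorem B (Dubrovin's conjecture).**

1. *$M(W,w,v)$ is irreducible, semisimple and algebraic. Its degrees are $\nu+\nu_a$ and its charge is $1-2\nu$.*
2. *The irreducible semisimple algebraic Frobenius manifolds with degrees in $(0,1]$ are exactly the $M(W,w,v)$ with $\nu=\nu_1$. Up to Legendre transformations, they correspond bijectively to quasi-Coxeter classes in irreducible finite Coxeter groups, taken up to diagram automorphisms.*
3. *If an algebraic semisimple manifold has positive degrees and $d\ge0$, then its element $w$ is quasi-Coxeter. If only positive degrees are assumed, then every genus zero datum with irreducible $W$ occurs.*

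So positivity alone is not enough for the conjecture to hold.

The Lyashko–Looijenga map is given by the coefficients $\sigma=(\sigma_1,\dots,\sigma_n)$ of the characteristic polynomial of multiplication by $E$.

**Theorem C (degrees).** *For $M(W,w,v)$ put $K=\mathbb C(t,F)$. Then $[K:\mathbb C(\sigma)]=|\mathrm{Red}(w)|$. If $v$ has trivial stabilizer in $W$, then*
$$|\mathrm{Red}(w)|=\frac{n!}{\prod_a(\nu+\nu_a)}\,[K:\mathbb C(t)].$$

For regular elements of Weyl groups, a formula of this shape was found case by case in [DLM], with an integer factor $\delta_w$. Theorem C shows that $\delta_w$ is the algebraic degree of the prepotential.

Besides standard facts on Riemann surfaces and Fuchsian systems, we use Dubrovin's local theory (§2) and one further result: the Hurwitz action on $\mathrm{Red}(w)$ is transitive when $w$ is quasi-Coxeter [BGRW].

## 2. Preliminaries

The facts in this section are standard; see [D1, Lecture 3] and [D2, Lecture 5].

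### Canonical coordinates

At a generic point there are coordinates $u_i$ such that the $\partial_i=\partial/\partial u_i$ are the basic idempotents and
$$e=\sum\partial_i,\qquad E=\sum u_i\partial_i,\qquad \eta=\sum h_i^2\,du_i^2 .$$
The $u_i$ are the eigenvalues of multiplication by $E$. The matrix $\Gamma$ with entries $\gamma_{ij}=\partial_jh_i/h_j$ for $i\ne j$ and $\gamma_{ii}=0$ is symmetric, and
$$\partial_k\gamma_{ij}=\gamma_{ik}\gamma_{kj}\ \ (i,j,k\text{ distinct}),\qquad e\Gamma=0,\qquad E\Gamma=-\Gamma. \tag{2.1}$$

Put $U=\mathrm{diag}(u_i)$, $P_k=\partial_kU$, $V=[\Gamma,U]$ and $V_k=[\Gamma,P_k]$. The system
$$\partial_k\psi_i=\gamma_{ik}\psi_k\ \ (k\ne i),\quad e\psi=0,\qquad\text{equivalently}\quad\partial_k\psi=V_k\psi, \tag{2.2}$$
has an $n$-dimensional solution space $\mathcal V$. On it the dot product is constant and $E$ acts as the skew-symmetric matrix $V$. The eigenvalues $\mu_a$ of $V$ form the *spectrum*, which is symmetric about 0. We write $\mathcal V_\mu$ for the eigenspaces. We have $h\in\mathcal V_{-d/2}$, and the degrees are $1-d/2-\mu_a$.

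Identify $\xi\in\mathbb C^n$ with the tangent vector $\sum(\xi_i/h_i)\partial_i$. Then $\eta$ becomes the dot product, $\mathcal V$ becomes the space of flat fields, and $P_i$ becomes multiplication by $\partial_i$. For $\psi,\psi'\in\mathcal V$,
$$d(\partial_\psi\partial_{\psi'}F)=\sum_i\psi_i\psi'_i\,du_i,\qquad EF=(3-d)F+(\text{polynomial in } t \text{ of degree}\le2). \tag{2.3}$$

Conversely, a symmetric solution of (2.1), together with an eigenvector $h\in\mathcal V$ with no identically zero component, defines a Frobenius manifold. Changing $h$ while keeping $\Gamma$ is a *Legendre transformation*. The manifold is a product exactly when $\Gamma$ is block diagonal.

The flat 1-forms are $\sum h_i\psi_i\,du_i$. Thus the manifold is almost algebraic exactly when all elements of $\mathcal V$ are algebraic in $u$. If $F$ is algebraic, then $u$ is algebraic in $t$, so this condition holds.

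### Periods

For $\kappa\in\frac12+\mathbb Z$ consider the compatible system
$$\partial_kx_i=\gamma_{ik}x_k\ \ (k\neq i),\qquad(\partial_\lambda+e)x=0,\qquad(\lambda\partial_\lambda+E)x=\kappa x. \tag{2.4}$$
It is equivalent to
$$(\lambda-U)\partial_\lambda x=(\kappa-V)x,\qquad\partial_kx=V_kx-P_k\partial_\lambda x. \tag{2.5}$$
Let $\mathcal S_\kappa$ be its $n$-dimensional space of solutions near $\lambda=+\infty$. The operator $\partial_\lambda$ maps $\mathcal S_\kappa$ to $\mathcal S_{\kappa-1}$. Differentiation shows that
$$(x,y)=x^T(\lambda-U)y$$
is a constant perfect pairing of $\mathcal S_\kappa$ with $\mathcal S_{-1-\kappa}$, and that $(\partial_\lambda x,y)=-(x,\partial_\lambda y)$.

The residue of (2.5) at $u_i$ has rank one and trace $\kappa$. So a hyperplane of solutions is holomorphic at $u_i$. A complement is spanned by the *root*
$$\alpha_i=C_\kappa(\lambda-u_i)^\kappa\big(\varepsilon_i+O(\lambda-u_i)\big).$$
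Here $\varepsilon_i$ is the $i$-th unit vector, $C_{-1/2}=\sqrt2$ and $C_{\kappa-1}=\kappa C_\kappa$. A path from $+\infty$ to $u_i$ determines the root up to sign, and $\partial_\lambda$ maps roots to roots.

In $\mathcal S_{-1/2}$ we have $(\alpha_i,\alpha_i)=2$, and the local monodromy $s_i$ is the orthogonal reflection in $\alpha_i$. For a distinguished system of paths put $G_{ij}=(\alpha_i,\alpha_j)$. This is the symmetrized Stokes matrix.

## 3. The construction

Fix $\mathbf s$ and $\mathcal L$. The Hurwitz space $\mathcal H$ consists of pairs $(u,\varrho)$. Here $u$ is an $n$-element subset of $\mathbb C$, and $\varrho:\pi_1(\mathbb C\setminus u,+\infty)\to W$ is a homomorphism sending a standard system of loops to a tuple in the Hurwitz orbit of $\mathbf s$.

The space $\mathcal H$ is a connected finite unramified cover of the configuration space. By Riemann's existence theorem it is an algebraic variety, and the associated $W$-covers of $\mathbb P^1$ form an algebraic family over it.

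An *equivariant function* is an $\mathfrak h$-valued multivalued holomorphic function on $\mathbb C\setminus u$ with monodromy $\varrho$ and moderate growth. Its expansion at infinity lies in $\mathcal K$. Let $\mathcal R$ be the space of equivariant functions that are bounded near every $u_i$. Let $\alpha_i\in\mathfrak h$ be a root of the local monodromy at $u_i$, with $\langle\alpha_i,\alpha_i\rangle=2$. Near $u_i$, an element of $\mathcal R$ has the form
$$x=(\text{holomorphic, with values in }\alpha_i^\perp)+\alpha_i(\lambda-u_i)^{1/2}\big(b_i+O(\lambda-u_i)\big). \tag{3.1}$$

For any $W$-valued monodromy on a punctured sphere, with local monodromies $g_j$, the locally bounded equivariant functions form a vector bundle $\mathcal E$ on $\mathbb P^1$. Its degree is
$$\deg\mathcal E=-\tfrac12\sum_j\operatorname{rank}(g_j-1). \tag{3.2}$$
Indeed, the local exponents lie in $[0,1)$, and the nonzero ones are symmetric about $\frac12$ because $g_j$ is real. Global sections of $\mathcal E$ are invariant constants, by the maximum principle.

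**Lemma 3.1.** *The map $\mathcal R\to\mathcal K/\mathcal L$ is bijective over a nonempty Zariski open set $\mathcal H^\circ\subset\mathcal H$. For the standard condition, $\mathcal H^\circ=\mathcal H$.*

*Proof.* For the standard condition, the kernel and cokernel are $H^0(\mathcal E)$ and $H^1(\mathcal E)$. We have $H^0(\mathcal E)=\mathfrak h^W=0$ and $\chi(\mathcal E)=r-\frac12(n+r-f)=0$. So both vanish.

For general $\mathcal L$ the index is still zero, because $\dim L_p+\dim L_{-p}=\dim\mathfrak h_p$ for $p\neq0$. After bounding the pole order at infinity, we obtain a map between algebraic vector bundles of equal rank on $\mathcal H$. It suffices to prove that it is generically injective.

Let $\{x,y\}$ denote the coefficient of $\lambda^{-1}$ in $\langle x,y\rangle$. For $x,y\in\mathcal L$,
$$\{\partial_\lambda x,y\}=\sum_pp\,\langle x_p,y_{-p}\rangle=0. \tag{3.3}$$
Where the kernel $\mathcal R\cap\mathcal L$ has locally constant dimension, each of its elements extends to a holomorphic family $x(\lambda,u)$ in the kernel. The function $\langle\partial_\lambda x,\partial_ix\rangle$ is rational in $\lambda$. By (3.1), its only possible finite pole is $u_i$, with residue $-b_i^2/2$. By (3.3), its residue at infinity is zero.

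Hence all $b_i$ vanish, and $\partial_\lambda x$ lies in the kernel too. If the kernel were nonzero, a nonzero element of smallest order at infinity would therefore be constant. This contradicts $\mathfrak h^W=0$. ∎

Over $\mathcal H^\circ$ there is thus a unique equivariant function $\varphi_i\in\mathcal L$ such that
$$\varphi_i=\delta_{ij}\,\frac{\alpha_i}{\sqrt{2(\lambda-u_i)}}+O(1)\qquad\text{near each }u_j. \tag{3.4}$$
It is found by linear algebra in an algebraic family, so its coefficients at infinity are algebraic in $u$. We have
$$\partial_k\varphi_i=\gamma_{ik}\varphi_k\ \ (k\ne i),\qquad(\partial_\lambda+e)\varphi_i=0,\qquad(\lambda\partial_\lambda+E)\varphi_i=-\tfrac12\varphi_i, \tag{3.5}$$
where $\gamma_{ik}(u)$ is defined by matching the singular terms at $u_k$. In each case the difference of the two sides lies in $\mathcal R\cap\mathcal L=0$.

For a symmetric group and the standard condition, the first equation in (3.5) is Rauch's formula for the canonical bidifferential, as used in [Sh] and [R]. Higher order poles at infinity were considered in that setting by Milanov [Mil].

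*Proof of Theorem A(1).* By (3.3), the form $\{\,,\}$ descends to $\mathcal Q$. Let $\Psi_i\in\mathcal Q$ be the class of $\varphi_i$. The residue theorem and (3.4) give $\{\Psi_i,\Psi_j\}=\delta_{ij}$. So the $\Psi_i$ form an orthonormal basis of $\mathcal Q$. By (3.5),
$$\partial_k\Psi_i=\gamma_{ik}\Psi_k\ \ (k\ne i),\qquad e\Psi_i=0,\qquad E\Psi_i=(-\tfrac12-\lambda\partial_\lambda)\Psi_i. \tag{3.6}$$
Applying $\partial_k$ to $\{\Psi_i,\Psi_k\}=0$ gives $\gamma_{ik}=\gamma_{ki}$. The compatibility conditions of (3.6) then give (2.1). Moreover,
$$b\longmapsto\psi^b=(\{\Psi_i,b\})_i\quad\text{is an isomorphism}\quad\mathcal Q_p\to\mathcal V_{p+1/2}. \tag{3.7}$$

Call $v\in\mathcal Q_p$ **admissible** if no component of $\psi^v$ vanishes identically. Then $\Gamma$ and $h=\psi^v$ define $M(\mathbf s,\mathcal L,v)$. It is almost algebraic, and $-d/2=p+\frac12$.

By (3.5), the map $a\mapsto(\langle\varphi_i,a\rangle)_i$ sends $\mathfrak h$ to $\mathcal S_{-1/2}$. It intertwines the local monodromies, and by (3.4) it sends roots to roots. Comparing $s_i\alpha_j$ on the two sides gives
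$$G_{ij}=\langle\alpha_i,\alpha_j\rangle. \tag{3.8}$$

Suppose $W$ is irreducible. Then $G$ is not block diagonal, so neither is $\Gamma$. If $\psi_i\equiv0$ and $\psi_k\not\equiv0$ for some $\psi\in\mathcal V$, then $\gamma_{ik}=0$ by (2.2). So a nonzero $\psi$ with a vanishing component would make $\Gamma$ block diagonal. Hence every $v\neq0$ is admissible. ∎

## 4. The monodromy of an almost algebraic manifold

Let $M$ be almost algebraic. For $\psi\in\mathcal V$, the function $\psi(\tau u)$ is algebraic in $\tau$. Hence $E$ acts diagonalizably on $\mathcal V$, with rational eigenvalues.

Choose a connected finite unramified cover $Y$ of a Zariski open subset of $\{u\in\mathbb C^n:u_i\ne u_j\}$ on which $\Gamma$ and all elements of $\mathcal V$ are single-valued and holomorphic. If $M$ is algebraic, we require the same of $t$ and $F$.

### Growth at infinity

A nonzero $x\in\mathcal S_\kappa$ has an expansion in terms $\lambda^q(\log\lambda)^j$. The part with the largest $q$ solves (2.2) and $\lambda\partial_\lambda x=(\kappa-V)x$. Since $V$ is diagonalizable, this part contains no logarithm. Thus
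$$x=\lambda^{\kappa-\mu(x)}\big(\ell(x)+o(1)\big),\qquad 0\neq\ell(x)\in\mathcal V_{\mu(x)},$$
which defines $\mu(x)$ and $\ell(x)$. Put $\mu(0)=\infty$. Counting dimensions in the filtration by $\mu$ shows that every eigenvector in $\mathcal V$ occurs as some $\ell(x)$. For $y\in\mathcal S_{-1-\kappa}$, letting $\lambda\to\infty$ gives
$$(x,y)=\ell(x)\cdot\ell(y)\qquad\text{if }\mu(x)+\mu(y)=0. \tag{4.1}$$

From now on fix a half-integer $\kappa>\max|\mu_a|$, and put $D=\partial_\lambda^{\kappa+1/2}$. Equip $\mathcal S_\kappa$ with the symmetric form
$$G(x,y)=(Dx,Dy)=\pm(x,D^2y).$$
The local monodromies on $\mathcal S_\kappa$ are $s_ix=x-G(x,\alpha_i)\alpha_i$.

*The roots form a basis of $\mathcal S_\kappa$.* Indeed, an element of $\mathcal S_{-1-\kappa}$ orthogonal to all of them is monodromy invariant, and hence entire in $\lambda$. It tends to zero at infinity, so it vanishes.

Order the paths so that the monodromy along a large positive circle is $c=s_1\cdots s_n$. Let $S$ be the bilinear form that is upper unitriangular in the basis $\alpha_i$ and satisfies $S+S^T=G$. The classical formula $c=-S^{-1}S^T$ (see [Mi]) gives
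$$G(x,y)=S(x,(1-c)y),\qquad N:=\ker G=\ker(1-c). \tag{4.2}$$
For $I\subset\{1,\dots,n\}$, let $\mathbb C^I$ be the span of the $\alpha_i$ with $i\in I$. The same formulas hold on $\mathbb C^I$ for the restrictions $G_I$, $S_I$ and the ordered product $c_I=\prod_{i\in I}s_i$.

### Braids

The spaces $\mathcal S_\kappa$ form a local system on $Y$. Let $\mathcal U$ be its monodromy group. It preserves $G$. It also preserves leading coefficients, since these are single-valued on $Y$. Therefore
$$\mu(Tx-x)>\mu(x)\qquad(T\in\mathcal U,\ x\ne0). \tag{4.3}$$
In particular, **every element of $\mathcal U$ is unipotent**.

**Lemma 4.1.** *For each $I$ there are $m\ge1$ and $T_I\in\mathcal U$ such that $T_I=c_I^m$ on $\mathbb C^I$, and $T_I=1$ on the complementary subspace $\{x:S(x,\mathbb C^I)=0\}$.*

*Proof.* Braids act on the tuple $\boldsymbol\alpha=(\alpha_i)$ by the moves $(\alpha_i,\alpha_{i+1})\mapsto(s_i\alpha_{i+1},\alpha_i)$. This action commutes with isometries and keeps the matrix of $S$ unitriangular.

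The image of $\pi_1(Y)$ has finite index in the pure braid group. Drag the paths along a loop in $Y$. This shows that for each braid $\beta$ in the image, $\beta\boldsymbol\alpha$ agrees with $T\boldsymbol\alpha$ up to signs, for some $T\in\mathcal U$. Pure braids commute with sign changes, so $\beta^2\boldsymbol\alpha=T^2\boldsymbol\alpha$. Thus every braid has a positive power that acts on $\boldsymbol\alpha$ as an element of $\mathcal U$. By conjugating braids, the same holds for every tuple in the orbit of $\boldsymbol\alpha$.

Use inverse moves to bring the $\alpha_i$ with $i\in I$ to the front, unchanged. The remaining vectors then span $\{x:S(x,\mathbb C^I)=0\}$. The full twist of the first $|I|$ strands applies $-c_I$ to the first $|I|$ vectors and fixes the others. Take a suitable even power of it. ∎

**Lemma 4.2.** *$G$ is real and positive semidefinite in the basis of roots. The $s_i$ generate a finite group $W$ on $\mathfrak h:=\mathcal S_\kappa/N$.*

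*Proof.* We adapt the argument of [Mi], which goes back to Vinberg and [DM]. By Lemma 4.1, all eigenvalues of every $c_I$ are roots of unity. For $I=\{i,j\}$ the trace of $c_I$ is $G_{ij}^2-2$ and its determinant is 1. So $G_{ij}\in2\cos(\pi\mathbb Q)$.

Every $c_I$ is therefore real, and $\det G_I=\det(1-c_I)\ge0$. Thus $G$ is positive semidefinite. The same reasoning applies to every Galois conjugate of $G$.

The numbers $G(g\alpha_i,\alpha_j)$ for $g\in W$ are thus integers of a fixed number field, all of whose conjugates lie in $[-2,2]$. There are finitely many such integers, and these numbers determine $g$. ∎

Call $I$ a *circuit* if it is minimal among the sets whose roots are linearly dependent in $\mathfrak h$. Then $\ker G_I$ is spanned by a single vector $\delta_I\in N$. The vectors $\delta_I$ span $N$.

**Lemma 4.3.** *For a circuit $I$ we have $T_Ix=x+m_I\,S(x,\delta_I)\,\delta_I$, with $m_I\ne0$.*

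*Proof.* On $\mathbb C^I/\mathbb C\delta_I\subset\mathfrak h$, the operator $c_I^m$ is unipotent and has finite order, so it is trivial. Thus $c_I^mx=x+\theta(x)\delta_I$ on $\mathbb C^I$, for a $c_I$-invariant functional $\theta$.

The characteristic polynomial $\det(zS_I+S_I^T)$ of $c_I$ is palindromic, so its root $z=1$ has even multiplicity. The corresponding eigenspace is a line. Hence $c_I$ has infinite order, and $\theta\neq0$.

The invariant functionals form a line, spanned by $S(\cdot,\delta_I)$. This proves the formula on $\mathbb C^I$. It holds on the complementary subspace by Lemma 4.1. ∎

**Proposition 4.4.** *We have $N\subset\operatorname{im}(1-c)$. Consequently $f:=\dim\mathfrak h^c$ equals $\dim N$, and $n=\dim\mathfrak h+f$.*

*Proof.* The form $S$ is skew-symmetric on $N$. Suppose that $S(\delta_I,\delta_J)\neq0$ for two circuits. On the plane spanned by $\delta_I$ and $\delta_J$, the operator $T_IT_J$ then has trace
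$$2-m_Im_J\,S(\delta_I,\delta_J)^2\ne2 .$$
This contradicts unipotence. So $S$ vanishes on $N$.

By (4.2), $\operatorname{im}(1-c)=\{y:S(N,y)=0\}$, and this space contains $N$. Thus $1-c$ induces an isomorphism $\mathfrak h^c\to N$. ∎

The eigenvalues of $c$ are $e^{2\pi i(\kappa-\mu_a)}$, and the eigenvalue 1 has multiplicity $2f$. So the spectrum contains exactly $f$ positive and $f$ negative elements of $\frac12+\mathbb Z$, counted with multiplicity.

**Lemma 4.5.**

1. *If $0\ne\delta\in N$ and $\mu(x)=-\mu(\delta)$, then $S(x,\delta)$ is a nonzero constant times $\ell(x)\cdot\ell(\delta)$.*
2. *For $0\neq\delta\in N$, the number $\mu(\delta)$ lies in $\frac12+\mathbb Z_{\ge0}$. Every eigenvector in $\mathcal V$ with such an eigenvalue equals $\ell(\delta)$ for some $\delta\in N$.*
3. *$N=\ker D$.*

*Proof.* (1) Being monodromy invariant, $\delta$ is a polynomial in $\lambda$. Its degree is $\kappa-\mu(\delta)<2\kappa$. By Proposition 4.4, choose $z$ with $(c-1)z=\delta$. Then
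$$z=\frac{\delta\log\lambda}{2\pi i}+(\text{a Laurent series at }\infty\text{ of degree at most }2\kappa).$$
Apply $D^2=\partial_\lambda^{2\kappa+1}$. The Laurent series contributes $O(\lambda^{-2\kappa-2})$. For $0\le k\le2\kappa$, the term $\lambda^k\log\lambda$ becomes a nonzero multiple of $\lambda^{k-2\kappa-1}$.

So $\mu(D^2z)=\mu(\delta)$, and $\ell(D^2z)$ is a nonzero multiple of $\ell(\delta)$. Now $S(x,\delta)=-G(x,z)=\mp(x,D^2z)$, and (4.1) applies.

(2) For a circuit $I$, choose $x$ with $\mu(x)=-\mu(\delta_I)$ and $\ell(x)\cdot\ell(\delta_I)\ne0$. By (1) and Lemma 4.3, $T_Ix-x$ is a nonzero multiple of $\delta_I$. Then (4.3) gives $\mu(\delta_I)>-\mu(\delta_I)$. Since the $\delta_I$ span $N$, and elements of $N$ are polynomials, the first assertion follows. The second follows by counting dimensions, since $\dim N=f$.

(3) By (2), elements of $N$ are polynomials of degree at most $\kappa-\frac12$, so $D$ kills them. The inclusion $\ker D\subset N$ is clear. ∎

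## 5. Proof of Theorem A(2)

Keep the notation of §4. By Lemma 4.5(3), $D$ identifies $\mathfrak h$ isometrically with the span of the roots in $\mathcal S_{-1/2}$. Define $\mathfrak h$-valued functions $\varphi_i(\lambda,u)$ by
$$\langle\varphi_i,a\rangle=\text{the }i\text{-th component of the solution }a\in\mathfrak h .$$
They satisfy (3.5). Near $u_j$, every solution $a$ equals $\frac12(a,\alpha_j)\alpha_j$ plus a holomorphic solution. So the $\varphi_i$ also satisfy (3.4).

The $\varphi_i$ are equivariant for the tuple $(s_n,\dots,s_1)$, whose product is $w=c^{-1}$. By Proposition 4.4, this tuple is a genus zero datum.

Put $L_0=\mathfrak h_0$. For $p\ne0$, let $L_p\subset\mathfrak h_p$ be the span of the coefficients of $\lambda^p$ in $\varphi_i(\lambda,u)$, over all $i$ and $u$.

**Lemma 5.1.** *The $L_p$ form a boundary condition.*

*Proof.* Clearly $L_p=0$ for $p\gg0$. The coefficients of a solution $a=\sum a_q\lambda^q$ in $\mathfrak h$ satisfy
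$$e\,a_{q-1}=-q\,a_q. \tag{5.1}$$
This gives $L_p\subset L_{p-1}$ for $p\neq0$.

It remains to prove that $L_{-p}=L_p^\perp$ for $p>0$. Put
$$A=L_p^\perp=\{a\in\mathfrak h_{-p}:a_p\equiv0\},\qquad B=L_{-p}^\perp=\{b\in\mathfrak h_p:b_{-p}\equiv0\}.$$
The operator $D$ kills the polynomial part of $b$. So (5.1) shows that these two conditions are equivalent to
$$a=O(\lambda^{p-1})\qquad\text{and}\qquad Db=O(\lambda^{-p-\kappa-3/2}), \tag{5.2}$$
respectively.

*Orthogonality.* Write $a\in A$ as $Dx$ with $x\in\mathcal S_\kappa$. The leading term of $x$ either survives $D$ or has degree at most $\kappa-\frac12$. In both cases $x=O(\lambda^{p+\kappa-1/2})$. For $b\in B$, the constant $(a,b)=\pm(x,Db)$ is therefore $O(\lambda^{-1})$, so it is zero. Thus $A\subset L_{-p}$.

*Dimensions.* The leading exponents in $\mathcal S_{-1/2}$ are $q_j=-\frac12-\mu_j$. This multiset is invariant under $q\mapsto-1-q$. The growth filtrations of $\mathcal S_{-1/2}$ and $\mathcal S_{-1-\kappa}$, together with (5.2), give
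$$\operatorname{codim}A\le\#\{j:q_j\in p+\mathbb Z_{\ge0}\},$$
$$\operatorname{codim}B\le\#\{j:q_j\in-p+\mathbb Z_{\geq0},\ q_j\notin\mathbb Z_{\ge0}\}=\#\{j:q_j\in p+\mathbb Z_{<0},\ q_j\notin\mathbb Z_{<0}\}.$$
The two bounds add up to $\#\{j:q_j\in p+\mathbb Z,\ q_j\notin\mathbb Z_{<0}\}$. By the description of the eigenvalues of $c$ after Proposition 4.4, this number is $\dim\mathfrak h_{-p}$. Hence $\dim L_{-p}=\operatorname{codim}B\le\dim A$, and so $A=L_{-p}$. ∎

By construction $\varphi_i\in\mathcal L$. By Lemma 3.1, for generic $u$ these are the functions constructed in §3. So the two matrices $\Gamma$ agree. By (3.7), $h=\psi^v$ for a homogeneous $v$. Therefore $M\cong M(\mathbf s,\mathcal L,v)$.

For uniqueness, apply this procedure to a given $M(\mathbf s,\mathcal L,v)$. By (3.8), it recovers $\mathfrak h$ and the $\varphi_i$, and hence $\varrho$. It produces a boundary condition contained in $\mathcal L$, which equals $\mathcal L$ by self-duality. Finally $v=\sum h_i\Psi_i$. Changing the sign of $h_i$ also changes the sign of $\varphi_i$, so it does not affect $v$. ∎

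## 6. Proof of Theorem A(3)

By (3.7), the condition $L_{-1}=0$ means that $\pm\frac12$ is not in the spectrum.

### Sufficiency

Suppose that $L_{-1}=0$ and $d\ne3$. Represent each homogeneous $b\in\mathcal Q$ by a monomial in $\mathcal L$. Its exponent is not $-1$, so it has a monomial primitive $\hat b\in\mathcal K$.

Put $\chi^b_i=\{\varphi_i,\hat b\}$. By (3.5), $\partial_k\chi^b_i=\gamma_{ik}\chi^b_k$ for $k\ne i$, and $e\chi^b=\psi^b$. Equivalently, $\partial_k\chi^b=V_k\chi^b+P_k\psi^b$. By (2.3),
$$\chi^b\cdot\psi^a=\partial_a\partial_bF+\text{const}, \tag{6.1}$$
where $\partial_a$ is the flat field $\psi^a$. So the second derivatives of $F$ are algebraic in $u$. They include the flat coordinates.

Let $x\in\mathcal R$ be the unique function with $x\in\hat v+\mathcal L$. As in (3.5), $(\partial_\lambda+e)x=0$ and $\partial_ix=-k_i\varphi_i$ for some scalars $k_i(u)$. The class of $\partial_\lambda x=\sum k_i\varphi_i$ in $\mathcal Q$ is $v$. Hence $k_i=h_i$, that is,
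$$\partial_ix=-h_i\varphi_i. \tag{6.2}$$
It follows that $\partial_a\{x,\hat b\}=-\chi^b\cdot\psi^a$. Comparing with (6.1),
$$\partial_bF=-\{x,\hat b\}+(\text{an affine function of }t). \tag{6.3}$$

Thus the first derivatives of $F$ are algebraic in $u$. As in [R], the Euler identity (2.3) now recovers $F$, because $d\neq3$. Both $F$ and $t$ are algebraic in $u$, so $F$ is algebraic in $t$.

### Necessity

Suppose that $M$ is algebraic. We derive a contradiction in two cases.

- If $-\frac12$ is in the spectrum, put $k=1$ and choose $0\neq\psi\in\mathcal V_{-1/2}$.
- If it is not, but $d=3$, put $k=3$ and $\psi=h\in\mathcal V_{-3/2}$.

In both cases Lemma 4.5 gives $\mu\ge k/2$ on $N$.

Choose $y\in\mathcal S_\kappa$ in the generalized 1-eigenspace of $c$ with $\ell(y)=\psi$. Then $\delta'=(c-1)y$ lies in $N$, and
$$y=\sum_{j\ge0}y_j\,\lambda^{\kappa+k/2-j}+\frac{\delta'\log\lambda}{2\pi i},\qquad y_0=\psi,\quad\deg\delta'\le\kappa-\frac k2 .$$
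For $1\le j\le k$, equation (2.5) gives
$$(\partial_i-V_i)y_j=-(\kappa+k/2-j+1)\,P_iy_{j-1}.$$
View the $y_j$ as vector fields and rescale them by nonzero constants. The equation becomes $\nabla_Xy_j=X\circ y_{j-1}$.

If $k=1$, then $\psi\cdot y_1=\partial_\psi^2F+\text{const}$.

If $k=3$, then $y_0=e$. After translating the flat coordinates, $y_1=\sum t^a\partial/\partial t^a$. Two further integrations give
$$\psi\cdot y_3=\sum_a t^a\frac{\partial F}{\partial t^a}-2F+(\text{an affine function of }t).$$

In both cases $\psi\cdot y_k$ is single-valued on $Y$. So for every $T\in\mathcal U$, the coefficient of $\lambda^{\kappa-k/2}$ in $\psi\cdot(Ty-y)$ vanishes.

By Lemma 4.5(2), the coefficient of $\lambda^{\kappa-k/2}$ in $\psi\cdot\delta$ is a nonzero linear functional of $\delta\in N$. So some circuit $I$ has $\mu(\delta_I)=k/2$ and $\psi\cdot\ell(\delta_I)\neq0$. By Lemmas 4.3 and 4.5(1), $T_Iy-y$ is a nonzero multiple of $\delta_I$. This is a contradiction. ∎

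## 7. Proof of Theorem B

(1) By [BGRW], the choice of reduced factorization does not matter. Here $f=0$, so $L_{-1}=0$, and $d=1-2\nu\ne3$. Theorem A shows that the manifold is algebraic.

By (3.7), the spectrum is $\{\nu_a-\frac12\}$. The degrees are therefore $\{1+\nu-\nu_a\}=\{\nu+\nu_a\}$. The manifold is irreducible because $\Gamma$ is not block diagonal.

(2) Suppose that all degrees $1-d/2-\mu_a$ lie in $(0,1]$. The upper bound says that $-d/2$ is the smallest element of the spectrum. The largest element is then $d/2$, and positivity gives $d<1$. So the spectrum lies in $(-\frac12,\frac12)$.

By (3.7), $\mathcal Q_p=0$ unless $-1<p<0$. This forces $f=0$, and it forces $\mathcal L$ to be standard. We also get $\nu=\nu_1$.

If $W$ were reducible, uniqueness would place each $\varphi_i$ in the factor containing $\alpha_i$. Then $\Gamma$ would be block diagonal and the manifold would be a product. So the manifold is some $M(W,w,v)$ with $\nu=\nu_1$. Conversely, these manifolds have degrees in $(0,1]$, since $\nu_1+\nu_n=1$.

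Changing $v$ does not change $\Gamma$, and $\Gamma$ determines $(W,w)$ up to isometry. The isometries normalizing $W$ are generated by $W$ and the diagram automorphisms. This gives the bijection.

(3) Positive degrees and $d\geq0$ imply $|\mu_a|<1$. Theorem A(3) excludes $\pm\frac12$. Thus the spectrum does not meet $\frac12+\mathbb Z$, and $f=0$.

Finally, take any genus zero datum with irreducible $W$. Modify the standard condition by setting $L_1=\mathfrak h_0$ and $L_{-1}=0$. Choose $v$ corresponding to the largest eigenvalue of the spectrum. Then $d\le0$ and all degrees are at least 1. The manifold is algebraic by Theorem A(3). ∎

For example, any three reflections generating a dihedral group $I_2(m)$, $m\ge3$, give an algebraic Frobenius manifold with degrees $1,\frac52,4$. Its element $w$ is a reflection, which is not quasi-Coxeter.

## 8. Proof of Theorem C

Here $\mathcal H^\circ=\mathcal H$. By [BGRW], the covering $\sigma$ of the configuration space by $\mathcal H$ has degree $|\mathrm{Red}(w)|$. The function $x$ of §6 is
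$$x=\frac{v}{\nu}\lambda^\nu+\sum_{p<0}x_p\lambda^p .$$
Its coefficients are regular functions on $\mathcal H$. Since $(\lambda\partial_\lambda+E-\nu)x\in\mathcal R\cap\mathcal L=0$, the coefficient $x_p$ is homogeneous of degree $\nu-p$.

Identify $\mathcal Q$ with $\mathfrak h$ using the exponents $-1<p<0$. By (6.2),
$$t=-\sum_{-1<p<0}x_p\qquad\text{satisfies}\qquad\partial_it=h_i\Psi_i .$$
So $t$ is a system of flat coordinates, homogeneous of degrees $\nu+\nu_a$. By (6.3) and (2.3), $K\subset\mathbb C(\mathcal H)$.

### The Lyashko–Looijenga degree

The field $K$ is algebraic over $\mathbb C(t)$, so it contains all derivatives of $F$. At a generic point, the values of $t$ and of the third derivatives of $F$ determine the $u_i$ and the idempotents $h_i\Psi_i$. They therefore determine the $\Psi_i$ up to sign, and then $V$ by (3.6).

The coefficients of $\varphi=(\varphi_i)$ at infinity obey
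$$(p+\tfrac12+V)\,\varphi_{(p)}=(p+1)\,U\varphi_{(p+1)} .$$
The matrix on the left is invertible for $p<-1$. So the germs $\varphi_i$ are determined as well. Their coefficients span $\mathfrak h$, so their analytic continuation determines $\varrho$.

Thus $K$ separates generic points of $\mathcal H$. Hence $K=\mathbb C(\mathcal H)$ and $[K:\mathbb C(\sigma)]=|\mathrm{Red}(w)|$.

### An upper bound for $t$

We use the idea of Gronwall's area theorem. Let $\|\cdot\|$ be a $W$-invariant Hermitian norm, and put $x_\nu=v/\nu$. For $R>\max|u_i|$, Stokes' theorem on the $W$-cover gives
$$0\le\int_{|\lambda|<R}\|\partial_\lambda x\|^2\,dA=\pi\sum_pp\,\|x_p\|^2R^{2p}.$$
Hence
$$\sum_{p<0}|p|\,\|x_p\|^2\le\|v\|^2/\nu\qquad\text{whenever }\max|u_i|\le1 .$$
So $t$ is bounded on this part of $\mathcal H$. By the maximum principle, $x$ is also uniformly bounded there for $\lambda$ in any bounded set.

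### A lower bound for $t$

Assume that $v$ has trivial stabilizer. We claim that $t$ is bounded away from zero on the set where $\max|u_i|=1$.

Suppose instead that $t\to0$ along a sequence in this set. Pass to a subsequence along which the branch points converge to distinct points $z_1,\dots,z_m$, with multiplicities $n_j$. Some $z_j$ is nonzero. Since $W$ is finite, we may assume that the monodromies $w_j$ around the clusters are constant, with $w_1\cdots w_m=w$.

Each $w_j$ is a product of $n_j$ reflections. Therefore
$$n=\operatorname{rank}(w-1)\le\sum_j\operatorname{rank}(w_j-1)\le\sum_j n_j=n,$$
and $\operatorname{rank}(w_j-1)=n_j>0$ for every $j$.

By Montel's theorem, we may also assume that $x$ converges. The limit $x^*$ has monodromies $w_j$ and is bounded near each $z_j$. Since $t\to0$ and $\mathfrak h_{-1}=0$, there is $\epsilon>0$ such that $y=(\lambda\partial_\lambda-\nu)x^*$ satisfies
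$$y=O(|\lambda|^{-1-\epsilon})\ \text{ at }\infty,\qquad y=O(|\lambda-z_j|^{-1+\epsilon})\ \text{ at }z_j .$$

Let $\mathcal E^*$ be the bundle of locally bounded equivariant functions for the limiting monodromy. By (3.2), its degree is $-n$, so $\chi(\mathcal E^*)=0$. Also $H^0(\mathcal E^*)\subset\mathfrak h^w=0$. Hence $H^1(\mathcal E^*)=0$.

The estimates show that $\langle y,\cdot\rangle\,d\lambda$ is a holomorphic map from $\mathcal E^*$ to $\Omega^1_{\mathbb P^1}$. By Serre duality it is zero. Thus $x^*=v\lambda^\nu/\nu$. This function is unramified at a point $z_j\ne0$, so the nontrivial element $w_j$ fixes $v$. This contradiction proves the claim.

### The product formula

Let $\mathcal A$ be the integral closure of $\mathbb C[\sigma]$ in $K$. Scaling the branch points gives $\mathcal A$ a nonnegative rational grading, with $\mathcal A_0=\mathbb C$ and $\deg\sigma_j=j$.

By the upper bound and homogeneity, the coordinates of $t$ belong to $\mathcal A$. By the lower bound, homogeneity, and the density of $\mathcal H$ in $\operatorname{Spec}\mathcal A$, their common zeros lie in $\{\sigma=0\}$. So $\mathcal A/(t)$ is finite-dimensional. By the graded Nakayama lemma, $\mathcal A$ is finite over $\mathbb C[t]$.

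Compute the leading pole of the Hilbert series of $\mathcal A$, first over $\mathbb C[\sigma]$ and then over $\mathbb C[t]$. This gives
$$\frac{[K:\mathbb C(\sigma)]}{n!}=\frac{[K:\mathbb C(t)]}{\prod_a(\nu+\nu_a)},$$
which is the required formula. ∎

**A check.** In $H_3$, let $w$ be the cube of a Coxeter element. Its exponents are $\frac3{10},\frac5{10},\frac7{10}$, and $|\mathrm{Red}(w)|=50$. Theorems B and C give degrees $\frac35,\frac45,1$ and a prepotential of algebraic degree 4. This agrees with the known solution $(H_3)'$, which is defined over the extension $Z^4+t_3Z+t_2=0$ [FVW].
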